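\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An isodiametric theorem for all symmetric spaces\\ of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

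\begin{document}
\maketitle

\begin{abstract}
We solve the isodiametric problem in every Riemannian symmetric space of noncompact type: a set of diameter $D$ has volume at most that of a ball of radius $D/2$, and balls are the only extremal sets, up to null sets. The proof does not use the classification, so it includes the exceptional spaces and those with nonreduced root systems. It also applies to all invariant Finsler metrics. We derive the theorem from a sharp inequality of Brunn--Minkowski type with no curvature correction. A two-point maximum principle for the heat equation reduces this inequality to one of Blaschke--Santal\'o type on the full flag manifold of a real semisimple group. We then prove the latter by applying the Phragm\'en--Lindel\"of principle to the intertwining operators of the spherical principal series.
\end{abstract}

\section{Introduction}

The \emph{diameter} of a subset of a metric space is the supremum of the distances between its points. When the space carries a volume, the isodiametric problem is to find the largest sets of a given diameter. In Euclidean space these are the balls, by Bieberbach \cite{Bieberbach} and Urysohn \cite{Urysohn}, and the same is true in finite-dimensional normed spaces \cite{BuragoZalgaller}. The sphere and real hyperbolic space were treated by Schmidt \cite{Schmidt} and B\"or\"oczky--Sagmeister \cite{BoroczkySagmeister}. Homogeneity alone does not make balls optimal, as Rigot showed for Carnot groups \cite{Rigot}.

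Here we consider the Riemannian symmetric spaces of noncompact type. Examples are the hyperbolic spaces, the spaces of positive definite matrices of determinant one, and the bounded symmetric domains. Two standard tools are of little help in this setting. The two-point symmetrization of \cite{BoroczkySagmeister} needs reflections in hypersurfaces, which an irreducible space has only if its curvature is constant. The Riemannian Brunn--Minkowski inequality \cite{CMS} loses a factor when the Ricci curvature is negative. Our main result is the following.

\begin{theorem}[Isodiametric inequality]\label{thm:main}
Let $X$ be a Riemannian symmetric space of noncompact type, let $o\in X$, and let $D>0$. Every measurable set $A\subseteq X$ of diameter at most $D$ satisfies
\begin{equation}\label{eq:main}
 \vol(A)\le\vol\{x\in X\colon d(o,x)\le D/2\}.
\end{equation}
Equality holds if and only if $A$ differs from a ball of radius $D/2$ by a null set.
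\end{theorem}

Write $X=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of $o$. Let $\sigma$ be the geodesic symmetry at $o$. For $A,B\subseteq X$, define the \emph{half-difference set}
\begin{equation}\label{eq:half-difference}
 A\ominus B=\{x\in X\colon gx\in A\text{ and }g\sigma x\in B\text{ for some }g\in G\}.
\end{equation}
Thus one moves a geodesic segment from $B$ to $A$ so that its midpoint is at $o$, and records the endpoint that came from $A$. In $\R^n$, with $G$ the group of translations, the same definition gives $(A-B)/2$. Since $d(x,\sigma x)=2d(o,x)$, Theorem~\ref{thm:main} is a consequence of the next statement.

\begin{theorem}[Half-difference inequality]\label{thm:half}
For all compact sets $A,B\subseteq X$,
\begin{equation}\label{eq:half}
 \vol(A)\vol(B)\le\vol(A\ominus B)^2.
\end{equation}
If the two sides are equal and positive, then there is a $g\in G$ such that $A=g(A\ominus B)$ and $B=g\sigma(A\ominus B)$, up to null sets.
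\end{theorem}

The proof has two parts. In the first, we show that a functional form of \eqref{eq:half-difference} is preserved by the heat flow. This step is modeled on the diffusion proofs of the Pr\'ekopa--Leindler inequality \cite{BartheCordero,Borell} and on Korevaar's concavity maximum principle \cite{Korevaar}. In probabilistic terms, it couples two Brownian motions by the symmetry at their midpoint; coupled random walks were recently applied to isodiametric inequalities in \cite{Coupled}. In Euclidean space, letting time tend to infinity would finish the argument. In $X$, a solution of the heat equation leaves a nonconstant profile on the flag manifold $\cF$, and an inequality on $\cF$ remains to be proved. It involves a kernel $Q\colon\cF\times\cF\to[0,1]$, defined in \eqref{eq:def-PQ}, which equals $|\xi-\eta|^2/4$ when $X$ is the hyperbolic disk.

\begin{theorem}[A Blaschke--Santal\'o inequality for full flags]\label{thm:flag}
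Let $F_1,F_2$ be positive continuous functions on $\cF$ such that
\begin{equation}\label{eq:polar}
 F_1(\xi)F_2(\eta)Q(\xi,\eta)\le1\qquad(\xi,\eta\in\cF).
\end{equation}
Then $\int_\cF F_1\cdot\int_\cF F_2\le1$, where both integrals are taken with respect to the $K$-invariant probability measure.
\end{theorem}

This is the second part of the proof. We exhibit the product of the two integrals as the value at $z=1$ of a holomorphic function on the right half-plane. Unitarity of the Knapp--Stein operators \cite{KnappStein} bounds this function on the imaginary axis by the square root of the same product, while \eqref{eq:polar} makes its growth polynomial. A related use of function theory occurs in the Fourier-analytic proof of the classical Blaschke--Santal\'o inequality by Bianchi--Kelly \cite{BianchiKelly}.

Section~\ref{sec:prelim} fixes the notation and states the results quoted from harmonic analysis. Section~\ref{sec:heat} carries out the reduction to the flag manifold, and Section~\ref{sec:flag} proves Theorem~\ref{thm:flag}. Theorems~\ref{thm:half} and \ref{thm:main}, with their equality cases, are proved in Section~\ref{sec:proof}. Section~\ref{sec:consequences} treats Finsler metrics and flat factors.

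\section{Preliminaries}\label{sec:prelim}

\subsection{The symmetric space and admissible triples}

We use the standard structure theory, as in \cite{HelgasonGGA}. Let $\theta(g)=\sigma g\sigma$ be the Cartan involution, $\fg=\fk\oplus\fp$ the Cartan decomposition, and $\beta$ the Killing form. Equip $\fg$ with the inner product $\ip YZ=-\beta(Y,\theta Z)$. Theorem~\ref{thm:half} depends only on $G$, $\sigma$, and the invariant measure up to a scalar. We therefore prove it with $X$ carrying the metric induced by $\beta$, and return to the given metric only when deducing Theorem~\ref{thm:main}.

For $Y\in\fp$, let $Y^*(x)=\frac{d}{ds}\big|_{s=0}\exp(sY)x$ be the associated Killing field.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.3em]
 \item For every $x\in X$, the map $Y\mapsto Y^*(x)$ is an isomorphism from $\fp$ onto $T_xX$.
 \item The map $(g,x)\mapsto(gx,g\sigma x)$ from $G\times X$ to $X\times X$ is proper.
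\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=\exp(Z)o$ with $Z\in\fp$, and identify $T_xX$ with $\fp$ by means of $\exp(Z)$. Then $Y^*(x)$ is the $\fp$-component of $e^{-\operatorname{ad}Z}Y$, namely $\cosh(\operatorname{ad}Z)Y$. The operator $\operatorname{ad}Z$ is self-adjoint, so $\cosh(\operatorname{ad}Z)$ is positive definite. This proves (a).

If $gx$ and $g\sigma x$ stay in a bounded set, then $2d(o,x)=d(gx,g\sigma x)$ is bounded, and so is the midpoint $go$. Since $K$ is compact, (b) follows.
\end{proof}

By (b), the half-difference of two compact sets is compact. Moreover, if compact sets $A_j$ and $B_j$ decrease to $A$ and $B$, then $A_j\ominus B_j$ decreases to $A\ominus B$.

Call a triple $(f_1,f_2,w)$ of nonnegative functions on $X$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
 f_1(gx)f_2(g\sigma x)\le w(x)^2\qquad(g\in G,\ x\in X).
\end{equation}
The indicator functions of $A$, $B$, and $A\ominus B$ form such a triple.

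\subsection{The flag manifold}

Fix a maximal abelian subspace $\fa\subseteq\fp$ and a system of positive restricted roots $\alpha$, with multiplicities $m_\alpha$. We regard the roots as elements of $\fa$, and put $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$. Then $\ip\rho\alpha>0$ for every $\alpha>0$. Let $\fn$ be the sum of the positive root spaces, $N=\exp\fn$, and $\bar N=\theta N$. Define $H(g)\in\fa$ by the Iwasawa decomposition $g\in K\exp(H(g))N$.

Let $M$ be the centralizer of $\fa$ in $K$. The \emph{flag manifold} is
\begin{equation}
 \cF=K/M=G/M\exp(\fa)N,
\end{equation}
and $d\xi$ denotes its $K$-invariant probability measure. Put $\xi_0=eM$ and $\xi_\infty=w_0M$, where $w_0\in K$ represents the longest element of the Weyl group. The group $\bar N$ fixes $\xi_\infty$. Its orbit through $\xi_0$ is open and dense, and, for a suitable Haar measure,
\begin{equation}\label{eq:big-cell}
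 \int_\cF\varphi(\xi)\,d\xi
 =\int_{\bar N}\varphi(\bar n\xi_0)e^{-2\ip\rho{H(\bar n)}}\,d\bar n;
\end{equation}
see \cite[Ch.~I, \S5]{HelgasonGGA}. In particular, the $G$-orbit of $(\xi_0,\xi_\infty)$ is dense in $\cF\times\cF$.

Extend the adjoint action, $\theta$, $\beta$, and the inner product to the exterior power $\bigwedge^{\dim\fn}\fg$. Let $v$ be a unit vector spanning $\bigwedge^{\dim\fn}\fn$. It is fixed by $N$, is fixed up to sign by $M$, and is multiplied by $e^{2\ip\rho H}$ under $\exp H$, $H\in\fa$. For $\xi=kM$, the vector $v_\xi=kv$ is defined up to sign, and
\begin{equation}\label{eq:v-action}
 gv_\xi=\pm|gv_\xi|\,v_{g\xi},\qquad v_{\xi_\infty}=\pm\theta v.
\end{equation}
Define
\begin{equation}\label{eq:def-PQ}
 P(go,\xi)=|g^{-1}v_\xi|^{-1}=e^{-2\ip\rho{H(g^{-1}k)}},
 \qquad
 Q(\xi,\eta)=|\beta(v_\xi,v_\eta)|.
\end{equation}
The function $P$ is the Poisson kernel. It is positive and real-analytic, satisfies $P(o,\cdot)=1$, and obeys the change-of-variables formula \cite[Ch.~I, \S5]{HelgasonGGA}
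\begin{equation}\label{eq:RN}
 \int_\cF\varphi(g^{-1}\xi)P(go,\xi)\,d\xi=\int_\cF\varphi(\xi)\,d\xi.
\end{equation}

\begin{lemma}\label{lem:kernel}
The kernel $Q$ is continuous and symmetric, with $0\le Q\le1$ and $Q(\xi_0,\xi_\infty)=1$. For $g\in G$, $x\in X$, and $\xi,\eta\in\cF$,
\begin{align}
 P(gx,\xi)&=P(go,\xi)P(x,g^{-1}\xi),\label{eq:cocycle}\\
 Q(g^{-1}\xi,g^{-1}\eta)&=P(go,\xi)P(go,\eta)Q(\xi,\eta),\label{eq:covariance}\\
 P(\sigma x,\xi_0)&=P(x,\xi_\infty).\label{eq:antipode}
\end{align}
\end{lemma}

\begin{proof}
The first assertions follow from $Q(\xi,\eta)=|\ip{v_\xi}{\theta v_\eta}|$. Equation \eqref{eq:v-action} gives \eqref{eq:cocycle}, and together with the $G$-invariance of $\beta$ it gives \eqref{eq:covariance}. For \eqref{eq:antipode}, use $\sigma go=\theta(g)o$ and $|\theta(g)^{-1}v|=|g^{-1}\theta v|$.
\end{proof}

\subsection{The \texorpdfstring{$c$}{c}-function and the heat kernel}

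For $\re z>0$, put
\begin{equation}\label{eq:def-c}
 c(z)=\int_\cF Q(\xi,\eta)^{(z-1)/2}\,d\eta.
\end{equation}
By $K$-invariance, this does not depend on $\xi$. Clearly $c(1)=1$.

\begin{lemma}\label{lem:c}
The integral \eqref{eq:def-c} converges absolutely and has no zeros in $\re z>0$. The function $1/c(z)$ has polynomial growth in $\re z\ge1$.
\end{lemma}

\begin{proof}
Since $\bar N$ fixes $\theta v$, we have $Q(\xi_\infty,\bar n\xi_0)=|\bar nv|^{-1}=e^{-2\ip\rho{H(\bar n)}}$. By \eqref{eq:big-cell},
\[
 c(z)=\int_{\bar N}e^{-\ip{z\rho+\rho}{H(\bar n)}}\,d\bar n,
\]
which is Harish-Chandra's $c$-function. The Gindikin--Karpelevich theorem \cite[Ch.~IV, \S6]{HelgasonGGA} states that this integral converges absolutely for $\re z>0$ and equals
\[
 c_0\prod_\alpha
 \frac{2^{-z_\alpha}\Gamma(z_\alpha)}
 {\Gamma\big(\frac12(\frac12m_\alpha+1+z_\alpha)\big)\,
  \Gamma\big(\frac12(\frac12m_\alpha+m_{2\alpha}+z_\alpha)\big)},
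 \qquad z_\alpha=z\frac{\ip\rho\alpha}{\ip\alpha\alpha},
\]
where $c_0>0$ and $\alpha$ runs over the indivisible positive roots. No factor vanishes. The growth statement follows from the duplication formula and Stirling's formula.
\end{proof}

Let $h_t(x,y)$ be the kernel of the heat semigroup $e^{t\Delta}$. It is smooth, positive, symmetric, invariant under isometries, and of total mass one. The semigroup is strongly continuous on $C_0(X)$ and on $L^1(X)$. We need the following case of the asymptotic formula of Anker--Ji \cite[\S5.1]{AnkerJi}; see also \cite{APZ}. There is a constant $C_X>0$ such that, as $t\to\infty$,
\begin{equation}\label{eq:AJ}
 h_t(o,\exp(H)o)=(C_X+o(1))\,t^{-\frac12\dim\fa}
 \exp\left(-|\rho|^2t-\ip\rho H-\frac{|H|^2}{4t}\right),
\end{equation}
uniformly when $H-2t\rho$ stays in a bounded subset of $\fa$.

Finally, let $\kappa(x)$ be the element of the closed positive chamber of $\fa$ for which $x\in K\exp(\kappa(x))o$. The map $\kappa\colon X\to\fa$ is $1$-Lipschitz.

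\section{A heat-flow reduction to the flag manifold}\label{sec:heat}

\subsection{A two-point maximum principle}

Let $U_1,U_2,W$ be positive solutions of the heat equation on $X\times(0,\infty)$. Define a smooth function on $G\times X\times(0,\infty)$ by
\begin{equation}\label{eq:def-Phi}
 \Phi(g,x,t)=\log U_1(gx,t)+\log U_2(g\sigma x,t)-2\log W(x,t).
\end{equation}
Below, $\nabla$ and $\Delta$ act on the variable $x$. Put
\[
 p=\nabla\big(\log U_1(gx,t)\big),\qquad
 q=\nabla\big(\log U_2(g\sigma x,t)\big),\qquad
 \zeta=\nabla\log W(x,t).
\]
All three vectors lie in $T_xX$.

\begin{lemma}\label{lem:evolution}
We have
\begin{equation}\label{eq:evolution}
 \partial_t\Phi=\Delta\Phi+\tfrac12\ip{p+q+2\zeta}{\nabla\Phi}+\tfrac12|p-q|^2,
\end{equation}
and, for every $Y\in\fp$,
\begin{equation}\label{eq:g-derivative}
 \frac{d}{ds}\Big|_{s=0}\Phi(g\exp(sY),x,t)=\ip{p-q}{Y^*(x)}.
\end{equation}
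\end{lemma}

\begin{proof}
Since $g$ and $g\sigma$ are isometries, each of the three logarithms in \eqref{eq:def-Phi} solves $\partial_tu=\Delta u+|\nabla u|^2$. Hence
\[
 \partial_t\Phi-\Delta\Phi=|p|^2+|q|^2-2|\zeta|^2
 =\tfrac12\big(|p+q|^2-|2\zeta|^2\big)+\tfrac12|p-q|^2.
\]
This is \eqref{eq:evolution}, because $\nabla\Phi=p+q-2\zeta$. Equation \eqref{eq:g-derivative} follows from $\exp(sY)\sigma=\sigma\exp(-sY)$.
\end{proof}

The last term in \eqref{eq:evolution} has the wrong sign for a maximum principle in $x$ alone. By \eqref{eq:g-derivative}, it disappears when we also maximize over $g$.

\begin{proposition}[Preservation of admissibility]\label{prop:heat}
Let $(f_1,f_2,w)$ be an admissible triple in $C_c(X)$. Then $(e^{t\Delta}f_1,e^{t\Delta}f_2,e^{t\Delta}w)$ is admissible for every $t>0$.
\end{proposition}

\begin{proof}
We may assume that neither $f_1$ nor $f_2$ is identically zero. Fix $\varepsilon,T>0$, and put $U_i=e^{t\Delta}f_i$ and $W=e^{t\Delta}w+\varepsilon$. Consider the continuous function
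\[
 R(g,x,t)=e^{-\varepsilon t}\,\frac{U_1(gx,t)U_2(g\sigma x,t)}{W(x,t)^2}
\]
on $G\times X\times[0,T]$. The functions $U_i$ are bounded and tend to zero at infinity, uniformly for $t\in[0,T]$, while $W\ge\varepsilon$. By Lemma~\ref{lem:geometry}(b), the set $\{R\ge1\}$ is compact.

Suppose that this set is nonempty. Then $R$ attains its maximum, and it does so at a positive time, because $R<1$ at $t=0$. At the maximum point,
\[
 \partial_t\Phi\ge\varepsilon,\qquad\nabla\Phi=0,\qquad\Delta\Phi\le0,
\]
and the derivative \eqref{eq:g-derivative} vanishes for every $Y\in\fp$. Lemma~\ref{lem:geometry}(a) gives $p=q$. Now \eqref{eq:evolution} yields $\partial_t\Phi\le0$, a contradiction. Thus $R<1$ everywhere, and we let $\varepsilon\to0$.
\end{proof}

\subsection{The long-time limit}

The next lemma is a known consequence of \eqref{eq:AJ}; compare \cite{APZ}.

\begin{lemma}\label{lem:ratio}
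Put $y_t=\exp(2t\rho)o$. Uniformly for $x$ in compact subsets of $X$,
\begin{equation}\label{eq:ratio}
 \lim_{t\to\infty}\frac{h_t(x,y_t)}{h_t(o,y_t)}=P(x,\xi_0),
 \qquad
 \lim_{t\to\infty}\frac{h_t(x,\sigma y_t)}{h_t(o,y_t)}=P(x,\xi_\infty).
\end{equation}
\end{lemma}

\begin{proof}
Write $x=go$ and $g^{-1}=k\exp(H)n$, so that $H=H(g^{-1})$. Then
\[
 g^{-1}y_t=k\exp(2t\rho+H)\,n_to,\qquad n_t=\exp(-2t\rho)\,n\exp(2t\rho).
\]
The element $n_t$ tends to the identity, uniformly for $g$ in compact sets. Hence $\kappa(g^{-1}y_t)=2t\rho+H+o(1)$. Since $h_t(x,y_t)=h_t(o,g^{-1}y_t)$, formula \eqref{eq:AJ} shows that the first ratio tends to $e^{-2\ip\rho H}=P(x,\xi_0)$. The second limit follows from $h_t(x,\sigma y_t)=h_t(\sigma x,y_t)$ and \eqref{eq:antipode}.
\end{proof}

For $f\in C_c(X)$, define its \emph{boundary profile} by
\begin{equation}
 \widehat f(\xi)=\int_Xf(x)P(x,\xi)\,dx.
\end{equation}
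This function is continuous, and it is positive if $f\ge0$ and $f\not\equiv0$. Taking $\varphi=1$ in \eqref{eq:RN} gives
\begin{equation}\label{eq:mass}
 \int_\cF\widehat f=\int_Xf.
\end{equation}

\begin{proposition}[Boundary reduction]\label{prop:boundary}
If $(f_1,f_2,w)$ is an admissible triple in $C_c(X)$, then
\begin{equation}\label{eq:boundary}
 \widehat f_1(\xi)\widehat f_2(\eta)Q(\xi,\eta)\le\Big(\int_Xw\Big)^2
 \qquad(\xi,\eta\in\cF).
\end{equation}
\end{proposition}

\begin{proof}
Since $K$ commutes with $\sigma$, replacing $w(x)$ by $\min_{k\in K}w(kx)$ preserves admissibility. We may therefore assume that $w$ is $K$-invariant. Then $\widehat w$ is constant, and it equals $\int_Xw$ by \eqref{eq:mass}.

Proposition~\ref{prop:heat} gives
\[
 (e^{t\Delta}f_1)(y_t)\,(e^{t\Delta}f_2)(\sigma y_t)\le(e^{t\Delta}w)(y_t)^2.
\]
Divide by $h_t(o,y_t)^2$ and let $t\to\infty$. By Lemma~\ref{lem:ratio},
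\begin{equation}\label{eq:one-pair}
 \widehat f_1(\xi_0)\widehat f_2(\xi_\infty)\le\Big(\int_Xw\Big)^2.
\end{equation}
For $g\in G$, the triple $(f_1\circ g,f_2\circ g,w)$ is also admissible. Equations \eqref{eq:cocycle} and \eqref{eq:covariance} show that
\[
 \widehat{f\circ g}(\xi)=P(g^{-1}o,\xi)\widehat f(g\xi),
 \qquad
 Q(g\xi_0,g\xi_\infty)=P(g^{-1}o,\xi_0)P(g^{-1}o,\xi_\infty).
\]
Thus \eqref{eq:one-pair}, applied to the translated triple, is \eqref{eq:boundary} at $(g\xi_0,g\xi_\infty)$. These pairs are dense in $\cF\times\cF$.
\end{proof}

\section{Intertwining operators and proof of the flag inequality}\label{sec:flag}

\subsection{A holomorphic family of contractions}

For $\re z>0$, define
\begin{equation}\label{eq:def-T}
 (T_z\varphi)(\xi)=\frac1{c(z)}\int_\cF Q(\xi,\eta)^{(z-1)/2}\varphi(\eta)\,d\eta.
\end{equation}
By Lemma~\ref{lem:c} and Schur's test, $T_z$ is bounded on $L^2(\cF)$, and its matrix coefficients are holomorphic in $z$. It commutes with $K$. Since $Q$ is symmetric and $T_z1=1$, it also preserves integrals.

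These are the normalized intertwining operators of the spherical principal series along the line $\mathbb C\rho$. Their rationality on $K$-types and their unitarity for imaginary $z$ are classical \cite{HelgasonGASS,KnappStein,Kostant}. We derive directly the form that we need. For $x\in X$ and $z\in\mathbb C$, put
\begin{equation}
 e_{x,z}=P(x,\cdot)^{(1+z)/2}.
\end{equation}

\begin{lemma}\label{lem:intertwine}
Let $x,y\in X$.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.3em]
 \item If $\re z>0$, then $T_ze_{x,z}=e_{x,-z}$.
 \item If $\re z=0$, then $\ip{e_{x,z}}{e_{y,z}}=\ip{e_{x,-z}}{e_{y,-z}}$ in $L^2(\cF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=go$. By \eqref{eq:covariance},
\[
 Q(\xi,\eta)^{(z-1)/2}e_{x,z}(\eta)
 =e_{x,-z}(\xi)\,Q(g^{-1}\xi,g^{-1}\eta)^{(z-1)/2}P(go,\eta).
\]
Integrating in $\eta$ and using \eqref{eq:RN} proves (a).

Put $\phi_z(x)=\int_\cF e_{x,z}$, an entire function of $z$. Integrating (a) gives $\phi_z=\phi_{-z}$ for $\re z>0$, and hence for all $z$. Now let $\re z=0$ and $y=go$. By \eqref{eq:cocycle} and \eqref{eq:RN},
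\[
 \ip{e_{x,z}}{e_{y,z}}
 =\int_\cF P(g^{-1}x,g^{-1}\xi)^{(1+z)/2}P(go,\xi)\,d\xi
 =\phi_z(g^{-1}x).
\]
The last expression is even in $z$, which proves (b).
\end{proof}

\begin{proposition}[Contraction]\label{prop:contraction}
For $\re z>0$, the norm of $T_z$ on $L^2(\cF)$ is at most one.
\end{proposition}

\begin{proof}
By the Peter--Weyl theorem, $L^2(\cF)$ is the orthogonal sum of its $K$-isotypic components $\cH_\tau$, each of finite dimension. They are preserved by $T_z$, so it is enough to treat one of them.

Let $\cS$ be the space of differential operators on $\fp$ with constant complex coefficients. It is the direct sum of its $K$-isotypic components $\cS_\tau$. For $L\in\cS$, put
\[
 E(z)L=L\big(e_{\exp(Y)o,\,z}\big)\big|_{Y=0},
\]
where $L$ acts on $Y\in\fp$. Since $P(o,\cdot)=1$, this is a polynomial in $z$ with values in $C^\infty(\cF)$. The map $E(z)$ is $K$-equivariant, so it sends $\cS_\tau$ into $\cH_\tau$. Differentiating the identities of Lemma~\ref{lem:intertwine} gives
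\begin{equation}\label{eq:E-identities}
\begin{aligned}
 T_zE(z)L&=E(-z)L&&(\re z>0),\\
 \|E(z)L\|&=\|E(-z)L\|&&(\re z=0).
\end{aligned}
\end{equation}

We claim that $E(1)\cS_\tau=\cH_\tau$. Suppose that $\psi\in\cH_\tau$ is orthogonal to $E(1)\cS_\tau$. Then it is orthogonal to all of $E(1)\cS$. The real-analytic function $x\mapsto\int_\cF P(x,\xi)\overline{\psi(\xi)}\,d\xi$ therefore vanishes to infinite order at $o$, and so vanishes identically. By \eqref{eq:RN}, $\int_\cF\psi(g\xi)\,d\xi=0$ for every $g\in G$. Take $g=k\exp(t\rho)$ and let $t\to\infty$. Since $g\xi\to k\xi_0$ for every $\xi\in\bar N\xi_0$, dominated convergence gives $\psi(k\xi_0)=0$. Hence $\psi=0$, as claimed.

Restrict $E(z)$ to a subspace of $\cS_\tau$ that $E(1)$ maps isomorphically onto $\cH_\tau$. It becomes a square polynomial matrix, invertible for all but finitely many $z$. Consider the rational matrix function
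\[
 J(z)=E(-z)E(z)^{-1}.
\]
By \eqref{eq:E-identities}, it agrees with $T_z|_{\cH_\tau}$ on $\re z>0$, and thus has no poles there. It is unitary at all but finitely many points of the imaginary axis. Being rational and bounded along that axis, it has no poles on the axis or at infinity. The maximum modulus principle gives $\|J(z)\|\le1$ for $\re z\ge0$.
\end{proof}

\subsection{The Phragm\'en--Lindel\"of argument}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
Write $I=\int_\cF F_1\cdot\int_\cF F_2$. For $\re z>0$, define the holomorphic function
\begin{align}
 \Psi(z)&=\int_\cF F_1^{(1+z)/2}\,T_z\big(F_2^{(1+z)/2}\big)\label{eq:Psi-operator}\\
 &=\frac1{c(z)}\int_\cF\int_\cF F_1(\xi)F_2(\eta)
 \big(F_1(\xi)F_2(\eta)Q(\xi,\eta)\big)^{(z-1)/2}\,d\eta\,d\xi.\label{eq:Psi-kernel}
\end{align}
Then $\Psi(1)=I$. Proposition~\ref{prop:contraction} and the Cauchy--Schwarz inequality, applied to \eqref{eq:Psi-operator}, give
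\begin{equation}\label{eq:Psi-bound}
 |\Psi(z)|^2\le\int_\cF F_1^{1+\re z}\cdot\int_\cF F_2^{1+\re z}.
\end{equation}
In particular, $\Psi$ is bounded on $0<\re z\le1$. For $\re z\ge1$, the hypothesis \eqref{eq:polar} and formula \eqref{eq:Psi-kernel} give $|\Psi(z)|\le I/|c(z)|$. By Lemma~\ref{lem:c}, $\Psi$ has polynomial growth on the whole half-plane.

Fix $\varepsilon\in(0,1)$. The Phragm\'en--Lindel\"of principle on $\re z\ge\varepsilon$, with the boundary estimate \eqref{eq:Psi-bound}, yields
\[
 I^2=|\Psi(1)|^2\le\int_\cF F_1^{1+\varepsilon}\cdot\int_\cF F_2^{1+\varepsilon}.
\]
Letting $\varepsilon\to0$, we obtain $I^2\le I$.
\end{proof}

The bound is attained by $F_1=F_2=P(x,\cdot)$ for every $x\in X$, as \eqref{eq:RN} and \eqref{eq:covariance} show.

\section{Proof of the isodiametric theorem}\label{sec:proof}

\subsection{The inequality for functions and for sets}

\begin{theorem}[Functional form]\label{thm:functional}
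Every admissible triple $(f_1,f_2,w)$ of continuous functions satisfies
\begin{equation}\label{eq:functional}
 \int_Xf_1\cdot\int_Xf_2\le\Big(\int_Xw\Big)^2.
\end{equation}
\end{theorem}

\begin{proof}
By monotone convergence, we may assume that $f_1$ and $f_2$ have compact support. We may then multiply $w$ by a cutoff equal to one on the compact set $\supp f_1\ominus\supp f_2$. If either $f_i$ is zero, there is nothing to prove. Otherwise, for every $a>\int_Xw$, Proposition~\ref{prop:boundary} shows that $F_i=\widehat f_i/a$ satisfy \eqref{eq:polar}. Theorem~\ref{thm:flag} and \eqref{eq:mass} give $\int_Xf_1\cdot\int_Xf_2\le a^2$.
\end{proof}

\begin{lemma}\label{lem:indicators}
Let $A,B\subseteq X$ be nonempty and compact, and put $C=A\ominus B$. Then \eqref{eq:half} holds, and $(e^{t\Delta}1_A,e^{t\Delta}1_B,e^{t\Delta}1_C)$ is admissible for every $t>0$.
\end{lemma}

\begin{proof}
Let $A_j$ and $B_j$ be the closed $1/j$-neighborhoods of $A$ and $B$. The compact sets $C_j=A_j\ominus B_j$ decrease to $C$. The functions
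\[
 \big(1-j\,d(\cdot,A)\big)^+,\qquad
 \big(1-j\,d(\cdot,B)\big)^+,\qquad
 \big(1-j\,d(\cdot,C_j)\big)^+
\]
form an admissible triple in $C_c(X)$ and decrease pointwise to $1_A$, $1_B$, and $1_C$. Apply Theorem~\ref{thm:functional} and Proposition~\ref{prop:heat}, and let $j\to\infty$.
\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Only the equality statement remains. Put $C=A\ominus B$, and suppose that $\vol(A)\vol(B)=\vol(C)^2>0$. Define $\Phi$ by \eqref{eq:def-Phi} with
\[
 U_1=e^{t\Delta}1_A,\qquad U_2=e^{t\Delta}1_B,\qquad W=e^{t\Delta}1_C.
\]
By Lemma~\ref{lem:indicators}, $\Phi\le0$.

\smallskip
\noindent\emph{A point of contact.}
Put
\[
 m(x)=\sup_{g\in G}U_1(gx,1)U_2(g\sigma x,1)\le W(x,1)^2.
\]
The functions $U_i(\cdot,1)$ belong to $C_0(X)$, so they are bounded and uniformly continuous. Hence $m$ is continuous. The triple $(U_1(\cdot,1),U_2(\cdot,1),\sqrt m)$ is admissible, and the heat flow preserves integrals. Theorem~\ref{thm:functional} gives
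\[
 \vol(A)\vol(B)\le\Big(\int_X\sqrt m\Big)^2\le\Big(\int_XW(\cdot,1)\Big)^2=\vol(C)^2.
\]
It follows that $m=W(\cdot,1)^2$. The supremum defining $m(o)$ is positive, so it is attained at some $g_0\in G$. Thus $\Phi(g_0,o,1)=0$.

\smallskip
\noindent\emph{Propagation of the contact.}
Fix a compact subset of $X\times(0,\infty)$. For $(x,t)$ in this set and a unit vector $Y\in\fp$, let $\chi(s)=\Phi(g_0\exp(sY),x,t)$. Choose $\Lambda>0$, independent of $(x,t)$ and $Y$, so that $|\chi'|,|\chi''|\le\Lambda$ on $[-1,1]$. Taylor's formula at $s=\chi'(0)/\Lambda$ gives
\[
 0\ge\chi(s)\ge\chi(0)+\frac{\chi'(0)^2}{2\Lambda}.
\]
Put $u(x,t)=-\Phi(g_0,x,t)\ge0$. By \eqref{eq:g-derivative} and Lemma~\ref{lem:geometry}(a), the last inequality implies that $\frac12|p-q|^2\le\Lambda'u$ on the compact set, for some constant $\Lambda'$. Hence \eqref{eq:evolution} gives
\[
 \partial_tu\ge\Delta u+\tfrac12\ip{p+q+2\zeta}{\nabla u}-\Lambda'u.
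\]
So $e^{\Lambda't}u$ is a nonnegative supersolution of a linear parabolic equation with smooth coefficients, and $u(o,1)=0$. Apply the strong maximum principle \cite[Ch.~3]{ProtterWeinberger} on the product of an arbitrary ball about $o$ with an interval $[t_0,1]$, $0<t_0<1$. It follows that $u=0$ on $X\times(0,1]$; that is,
\[
 U_1(g_0x,t)U_2(g_0\sigma x,t)=W(x,t)^2\qquad(0<t\le1).
\]

Along a suitable sequence $t\to0$, the three solutions converge almost everywhere to their initial data. Therefore $1_A(g_0x)1_B(g_0\sigma x)=1_C(x)$ for almost every $x$. Up to null sets, $g_0C\subseteq A$ and $g_0\sigma C\subseteq B$. Since $\vol(A)\vol(B)=\vol(C)^2$, both inclusions are equalities up to null sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The closure $\bar A$ is compact and has diameter at most $D$. If $x\in\bar A\ominus\bar A$, then $2d(o,x)=d(gx,g\sigma x)\le D$ for some $g\in G$. Hence $\bar A\ominus\bar A$ lies in the ball of radius $D/2$ about $o$, and \eqref{eq:main} follows from \eqref{eq:half}. If equality holds in \eqref{eq:main}, then $\bar A\setminus A$ is null, $\bar A\ominus\bar A$ has full measure in that ball, and equality holds in \eqref{eq:half}. By Theorem~\ref{thm:half}, $A$ is a translate of the ball, up to a null set. The converse is clear.
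\end{proof}

\section{Consequences for Finsler metrics and flat factors}\label{sec:consequences}

Let $\nu$ be a norm on $\fa$ that is invariant under the Weyl group. It defines the invariant Finsler distance
\begin{equation}
 d_\nu(go,y)=\nu\big(\kappa(g^{-1}y)\big).
\end{equation}
For example, let $X$ consist of the positive definite $n\times n$ matrices of determinant one. Then $d_\nu(S,T)$ is a permutation-invariant norm of the vector of logarithms of the eigenvalues of $S^{-1}T$.

\begin{corollary}[Finsler metrics]\label{cor:finsler}
Theorem~\ref{thm:main} holds with $d_\nu$ in place of $d$, for every invariant norm $\nu$.
\end{corollary}

\begin{proof}
If $x=\exp(Z)o$ with $Z\in\fp$, then $\sigma x=\exp(-Z)o$, and so $d_\nu(\sigma x,x)=2d_\nu(o,x)$. The distance $d_\nu$ is continuous and $G$-invariant, and its closed balls are compact. These are the only properties of $d$ used in deducing Theorem~\ref{thm:main} from Theorem~\ref{thm:half}.
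\end{proof}

\begin{corollary}[Nonpositive curvature]\label{cor:flat}
Theorem~\ref{thm:main} holds in every simply connected Riemannian symmetric space of nonpositive curvature.
\end{corollary}

\begin{proof}
Such a space is either Euclidean, where the result is classical, or of the form $X\times\R^k$ with $X$ of noncompact type. In the second case, replace $G$ by $G\times\R^k$, $\fp$ by $\fp\oplus\R^k$, and $\sigma$ by $(\sigma,-\mathrm{id})$. Let $\R^k$ act trivially on $\cF$, and let $P$ be independent of the flat coordinate. Lemma~\ref{lem:geometry} remains valid. So does Lemma~\ref{lem:ratio}, with $(y_t,0)$ in place of $y_t$, because the additional factor $e^{-|a|^2/4t}$, $a\in\R^k$, tends to one locally uniformly. The remaining arguments of Sections~\ref{sec:heat} and \ref{sec:proof} apply without change, with the same Theorem~\ref{thm:flag}.
\end{proof}

\section{Concluding remarks}

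Theorem~\ref{thm:main} identifies the extremal sets, but its proof does not measure how close a nearly extremal set is to a ball. Such estimates are known in constant curvature \cite{BoroczkySagmeisterStability}. To obtain them here, one would need to replace the strong maximum principle in Section~\ref{sec:proof} by a quantitative argument.

A second question concerns Bruhat--Tits buildings, where the problem is to find the largest sets of vertices of a given diameter. Flag manifolds and intertwining operators are available over every local field. The proof of Proposition~\ref{prop:heat}, however, uses infinitesimal motions of the midpoint, and we do not know a discrete substitute for it.

\end{document}
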